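\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\hc}{\mathbf{H}^2_{\mathbb{C}}}
\newcommand{\hcb}{\overline{\mathbf{H}}{}^2_{\mathbb{C}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bn}{\mathbf{n}}

\begin{document}

\title[Dehn fillings of the magic 3-manifold]{Spherical CR uniformizations of Dehn fillings of the magic 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complex hyperbolic geometry, spherical CR uniformization, triangle groups, Dehn filling.}
\subjclass[2010]{20H10, 57M50, 22E40, 51M10.}

\begin{abstract}
We prove the conjecture of Ma and Xie that the 3-manifold at infinity of the complex hyperbolic triangle group $\Delta_{3,m,n;\infty}$ is the Dehn filling of the magic 3-manifold with slopes $m-2$ and $n-2$. We also fill the third cusp. If $a_1,a_2,a_3\geq 4$ are integers with $\sum\sin^2(\pi/a_k)\leq 1$, then the closed hyperbolic filling with slopes $a_k-2$ is the manifold at infinity of $\Delta_{3,a_1,a_2;a_3}$.

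The same argument completes the proof of Schwartz's discreteness conjecture for complex hyperbolic $(3,m,n)$ triangle groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A discrete subgroup of $\mathbf{PU}(2,1)$ acts properly on the complement $\Omega$ of its limit set in $\partial\hc=S^3$. When this action is free, the quotient of $\Omega$ is the \emph{manifold at infinity} of the group, and is said to admit a \emph{spherical CR uniformization}. It is not known which hyperbolic 3-manifolds arise in this way. Most known examples come from triangle groups.

A \emph{complex hyperbolic $(p,q,r)$ triangle group} is generated by complex involutions $I_1,I_2,I_3$ such that the mirrors of the pairs $(I_2,I_3)$, $(I_3,I_1)$, $(I_1,I_2)$ meet at angles $\pi/p$, $\pi/q$, $\pi/r$. The angle $\pi/\infty$ means that the mirrors are asymptotic. The group is denoted by $\Delta_{p,q,r;s}$ if the mirrors of $I_1$ and $I_3I_2I_3$ meet at angle $\pi/s$. By the manifold at infinity of a triangle group $\Gamma$ we mean that of its even subgroup $\Gamma^+=\langle I_1I_2,I_2I_3\rangle$.

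For $3\leq p\leq q\leq r$, Schwartz \cite{S-icm} conjectured that such a group is a discrete and faithful representation of the abstract triangle group exactly when neither $I_1I_3I_2I_3$ nor $I_1I_2I_3$ is elliptic. This is known for ideal triangles \cite{S-ideal}, for large $p$ \cite{S-book}, and for the triples $(3,3,n)$ \cite{PWX,PW}, $(3,n,\infty)$ \cite{XWX} and $(4,4,\infty)$ \cite{JWX}.

Let $N$ be the magic 3-manifold, the complement of the chain link $6^3_1$, with slopes as in \cite{MP}. For $3\leq a_1,a_2,a_3\leq\infty$, let $N[a_1,a_2,a_3]$ be obtained from $N$ by filling the $k$-th cusp with slope $a_k-2$ whenever $a_k$ is finite. The other cusps are left unfilled.

\begin{thm}[Deraux and Falbel \cite{DF}, Parker and Will \cite{PW}, Acosta \cite{Ac}]\label{thm:33n}
For $4\leq n\leq\infty$, the manifold at infinity of $\Delta_{3,3,n;\infty}$ is $N[3,n,\infty]$.
\end{thm}

\begin{thm}[Ma and Xie \cite{MX-magic}]\label{thm:MX}
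The manifolds at infinity of $\Delta_{3,\infty,\infty;\infty}$ and $\Delta_{3,4,\infty;\infty}$ are $N$ and $m295=N[4,\infty,\infty]$, respectively.
\end{thm}

\begin{conj}[Ma and Xie \cite{MX-magic}]\label{conj}
For $3\leq m\leq n\leq\infty$ with $n\geq4$, the manifold at infinity of $\Delta_{3,m,n;\infty}$ is the hyperbolic manifold $N[m,n,\infty]$.
\end{conj}

Two more cases, $(m,n)=(4,4)$ and $(4,6)$, are treated in \cite{MX-orb}, and the conjecture is restated in \cite{MXX}. Ma and Xie recently identified the manifolds at infinity of $\Delta_{4,4,n;\infty}$ as fillings of $s782$ \cite{MX-seq}. Like Acosta's, this is a one-parameter family of cusped manifolds. There is also a recent preprint \cite{QA} on the uniformization of seven links, whose text we have not been able to consult.

Less is known about closed manifolds. Schwartz gave the first closed hyperbolic example \cite{S-closed}. He obtained infinitely many more from a surgery theorem which is not effective \cite{S-book}. Another explicit example comes from a group of Granier \cite{Gra,MX-menger}.

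\subsection{Our result}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $4\leq a_1,a_2,a_3\leq\infty$ satisfy
\begin{equation}\label{eq:hyp}
\sin^2\frac{\pi}{a_1}+\sin^2\frac{\pi}{a_2}+\sin^2\frac{\pi}{a_3}\leq1 .
\end{equation}
Then $\Delta_{3,a_1,a_2;a_3}$ is discrete and has the presentation
$$\langle I_1,I_2,I_3\mid I_1^2,\ I_2^2,\ I_3^2,\ (I_2I_3)^3,\ (I_1I_3)^{a_1},\ (I_1I_2)^{a_2},\ (I_1I_3I_2I_3)^{a_3}\rangle,$$
where relations with infinite exponent are omitted. Its manifold at infinity is the hyperbolic 3-manifold $N[a_1,a_2,a_3]$.
\end{thm}

Condition \eqref{eq:hyp} always holds when $a_3=\infty$. So Theorem \ref{thm:main} contains Theorem \ref{thm:MX}, and together with Theorem \ref{thm:33n} it gives:

\begin{thm}\label{thm:conj}
Conjecture \ref{conj} is true.
\end{thm}

When all the $a_k$ are finite, Theorem \ref{thm:main} uniformizes a three-parameter family of closed hyperbolic 3-manifolds. To our knowledge it is the first explicit infinite family of closed hyperbolic examples. Up to order, the triples with all $a_k\geq4$ that violate \eqref{eq:hyp} are $(4,4,a)$ with $a<\infty$, $(4,5,5)$, $(4,5,6)$, $(4,5,7)$ and $(5,5,5)$. We make no claim about these.

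Our argument also allows $I_1I_3I_2I_3$ to be loxodromic.

\begin{thm}\label{thm:schwartz}
Let $4\leq m\leq n\leq\infty$. A complex hyperbolic $(3,m,n)$ triangle group is discrete and faithful if and only if $I_1I_3I_2I_3$ is not elliptic.
\end{thm}

With \cite{PWX,PW}, this proves Schwartz's conjecture whenever $p=3$.

The proofs in \cite{MX-magic} use Ford domains. We use instead the Dirichlet domain centered at the fixed point $o$ of $\langle I_2,I_3\rangle$.
\begin{itemize}
\item The orbit of $o$ is the vertex set of a complex of regular polygons lying in Lagrangian planes. The domain is bounded by the bisectors of the edges and diagonals at $o$. Their number grows with the $a_k$, but one inequality, Lemma \ref{lem:sector}, controls them for all values of the $a_k$.
\item We show that $\Omega$ is the boundary of a regular neighborhood of this complex. So every manifold at infinity in the family is a surgery on one fixed link.
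\item A symmetry of order three identifies the link exterior with $N$. A comparison with $\mathbb R$-Fuchsian groups then fixes the slopes.
\end{itemize}
A complex of the same kind, made of hexagons, underlies Granier's example \cite{Gra}. Our tessellation argument follows the usual proof of the Poincar\'e polyhedron theorem (compare \cite{DPP}). The flow in Section \ref{sec:manifold} uses the idea of Grove and Shiohama \cite{GS} for distance functions without critical points. Only the hyperbolicity of the fillings, which we quote from \cite{MP}, relies on computer calculation.

\medskip
\textbf{Outline of the paper}: Section \ref{sec:background} fixes notation. Section \ref{sec:rep} describes the groups and their polygons. In Section \ref{sec:dirichlet} we construct the Dirichlet domain and prove Theorem \ref{thm:schwartz}. In Section \ref{sec:manifold} we identify the manifold at infinity and prove Theorem \ref{thm:main}.

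\section{Background}\label{sec:background}

A general reference for this section is \cite{Go}.

\subsection{Complex hyperbolic plane}
Let $(z|w)=z_1\bar w_1+z_2\bar w_2$ on $\mathbb C^2$, and give $\mathbb C^3$ the form $\langle[z;s],[w;s']\rangle=(z|w)-s\bar s'$. We identify $\hc$ with the unit ball of $\mathbb C^2$. Its origin is $o$, with lift $\mathbf o=[0;1]$. For $z\in\hcb$ and $v\in\hc$ put
$$f_z(v)=\frac{|1-(z|v)|}{\sqrt{1-|v|^2}} .$$
If $z\in\hc$, then $\cosh(d(z,v)/2)=f_z(v)/\sqrt{1-|z|^2}$. For any lift $\mathbf z$, and lifts $\mathbf v,\mathbf w$ of equal norm, $f_z(v)/f_z(w)=|\langle\mathbf z,\mathbf v\rangle|/|\langle\mathbf z,\mathbf w\rangle|$. So this ratio is invariant under isometries.

Let $\Pi$ be a Lagrangian plane. The orthogonal projection onto $\Pi$ extends continuously to $\pi:\hcb\to\overline\Pi$. Over $\Pi$ it is a smooth bundle of closed disks, and over $\partial\Pi$ it is one-to-one. The normal bundle of $\Pi$ is $i\,T\Pi$.

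\subsection{Complex involutions and bisectors}
The complex involution with unit polar vector $\bn$ is $\mathbf z\mapsto\mathbf z-2\langle\mathbf z,\bn\rangle\bn$. For two distinct involutions let $x=|\langle\bn,\bn'\rangle|$. Their product is elliptic, parabolic or loxodromic according as $x<1$, $x=1$ or $x>1$. In the first case the mirrors meet at angle $\arccos x$.

A point $v\neq o$ is the image of $o$ under the involution with polar vector $[u_v;1]$, where $u_v$ is determined by $|u_v|>1$ and $v=2u_v/(1+|u_v|^2)$. Put $\epsilon=(|u_v|^2-1)/2$. The image of $\mathbf o$ is $\mathbf v=\mathbf o+[u_v;1]/\epsilon$, so
\begin{equation}\label{eq:ratio}
\frac{\langle\mathbf z,\mathbf v\rangle}{\langle\mathbf z,\mathbf o\rangle}=1-\frac{(z|u_v)-1}{\epsilon}.
\end{equation}
Thus the half-space $H(v)=\{z\in\hcb: f_z(v)\leq f_z(o)\}$ is given by $|(z|u_v)-1-\epsilon|\leq\epsilon$. In particular,
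\begin{equation}\label{eq:half}
z\in H(v)\ \Longrightarrow\ \re(z|u_v)\geq1,\ \text{ with equality only if }(z|u_v)=1 .
\end{equation}
The opposite half-space $\{f_z(v)\geq f_z(o)\}$ is star-shaped about $o$. It contains every $z$ with $\re(z|u_v)\leq1$.

\subsection{The magic 3-manifold}\label{sub:magic}
The link $6^3_1$ is the pretzel link $(2,2,2)$, a cyclic chain of three equal clasps. Orient it invariantly under its rotation of order three, and take the mirror image in which the linking numbers are $+1$. Let $\mathfrak m_k,\mathfrak l_k$ be the meridians and preferred longitudes. Then $H_1(N)$ is free on the $\mathfrak m_k$, and $\mathfrak l_k=\sum_{j\neq k}\mathfrak m_j$ in $H_1(N)$. The slope $n$ is $n\mathfrak m_k+\mathfrak l_k$. This is the convention of \cite{MP}, in which slope $1$ on one cusp gives the Whitehead link complement.

We use one consequence of \cite[Theorems 1.1--1.3]{MP}: a filling of some cusps of $N$ with integer slopes at least $2$ is hyperbolic, unless all three cusps are filled with slope $2$.

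\section{The representations of the triangle groups}\label{sec:rep}

\subsection{Normal form}
Let $\Gamma=\langle I_1,I_2,I_3\rangle$, where the mirrors of $I_2$ and $I_3$ meet at angle $\pi/3$. Put
$$S=I_1,\quad J_1=I_3,\quad J_2=I_2,\quad J_3=I_3I_2I_3,\quad B=I_2I_3 .$$
The $J_k$ are the three involutions of the group $G_0=\langle I_2,I_3\rangle$ of order six. Let $x_k$ be the invariant $x$ of the pair $S,J_k$.

\begin{defn}
The group $\Gamma$ is \emph{admissible} if $x_1^2+x_2^2+x_3^2\geq2$ and, for each $k$, either $x_k\geq1$ or $x_k=\cos(\pi/a_k)$ with $a_k\geq4$ an integer.
\end{defn}

From now on $\Gamma$ is admissible. We may assume that $J_k$ has polar vector $[\nu_k;0]$, where $\nu_1,\nu_2,\nu_3\in\mathbb R^2$ are unit vectors with sum zero. Note that $\sum_k|(z|\nu_k)|^2=\frac32|z|^2$. If $S$ fixed $o$ we would get $\sum x_k^2=3/2$. So $S$ has a polar vector $[u;1]$ with $|u|>1$. Writing $t=|u|^{-2}$, we have
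$$x_k^2=\frac{t}{1-t}\,|(u|\nu_k)|^2,\qquad \sum_k x_k^2=\frac{3}{2(1-t)},\qquad\text{and so}\quad t\geq\frac14 .$$
The three numbers $(u|\nu_k)$ have sum zero and determine $u$. Hence a triple $(x_k)$ with $\sum x_k^2\geq 2$ occurs exactly when it satisfies the triangle inequalities. It then determines $\Gamma$ up to holomorphic or antiholomorphic conjugacy. In particular, the groups of Theorem \ref{thm:main} exist and are admissible.

Let $\kappa=\operatorname{Im}(Bu|u)$. Then $\kappa=0$ exactly when $u$ is a multiple of a real vector. In that case one $x_k$ is the sum of the other two, so $\sum x_k^2\geq3$ and $t\geq1/2$. Replacing $u$ by $\bar u$ if necessary, we assume $\kappa\geq0$. In a suitable unitary basis, with $\omega=e^{2\pi i/3}$, we have $B=\operatorname{diag}(\omega,\bar\omega)$, and the $J_k$ are the maps $(z_1,z_2)\mapsto(\bar\omega^jz_2,\omega^jz_1)$. If $u=(u_1,u_2)$ in this basis, then $\kappa=\frac{\sqrt3}{2}(|u_1|^2-|u_2|^2)$.

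The six vectors $gu$, $g\in G_0$, are distinct. Since $B+B^{-1}=-1$ and $x_k^2\geq1/2$,
\begin{equation}\label{eq:gram}
t\re(u|B^{\pm1}u)=-\tfrac12,\qquad c_k:=t\,(u|J_ku)=1-2(1-t)x_k^2\leq t .
\end{equation}
It follows that
\begin{equation}\label{eq:sum}
|u+B^{\pm1}u|=|u|\leq2,\qquad |u+J_ku|^2=4+\frac{4(1-t)}{t}\,(1-x_k^2).
\end{equation}

\subsection{The polygons}
Let $G$ be the abstract group generated by involutions $I_1,I_2,I_3$ with the relations $B^3=1$, and $(SJ_k)^{a_k}=1$ for those $k$ with $x_k<1$. It maps onto $\Gamma$, injectively on $G_0$. A \emph{vertex} is an element of $G/G_0$. We use the same letter for a vertex and for the corresponding point of $\Gamma o$.

An \emph{edge} is a $G$-translate of $\{o,So\}$. If $x_k\leq1$, a \emph{polygon of type $k$} is a translate of
$$P_k=\{p_j=(SJ_k)^jo:\ j\in\mathbb Z\}.$$
It has $a_k$ vertices if $x_k<1$, and is infinite if $x_k=1$. Vertices, edges and polygons are called \emph{cells}. A \emph{diagonal} is a pair of non-consecutive vertices of a finite polygon. Two vertices are \emph{neighbors} if they form an edge or a diagonal.

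The edges at $o$ are $\{o,v_g\}$, where $v_g=gSo$ and $g\in G_0$. We have $u_{v_g}=gu$. The polygons at $o$ are the $gP_k$, and the edges of $gP_k$ at $o$ are those labeled $g$ and $gJ_k$.

The polygon $P_k$ is regular and lies in the Lagrangian plane $\Pi_k=\hc\cap(\mathbb Ru+\mathbb RJ_ku)$. Its \emph{center} is
$$q_k=\frac{2(u+J_ku)}{|u+J_ku|^2},\qquad\text{which satisfies}\quad (q_k|u)=(q_k|J_ku)=1 .$$
This is the fixed point of $SJ_k$. It lies on $\partial\hc$ when $x_k=1$.

Put $r=\sqrt{t/(1-t)}$ and $\bn_1=r[u;1]$. Let $\bn_0$ be the unit polar vector of $J_k$ with $\langle\bn_1,\bn_0\rangle=x_k$. Write $[j]=\sin(j\pi/a_k)/\sin(\pi/a_k)$, or $[j]=j$ if $x_k=1$. The involution $(SJ_k)^jJ_k$ sends $o$ to $p_j$, and its unit polar vector is $\bn_j=[j]\bn_1-[j-1]\bn_0$. So $p_j$ has the lift
\begin{equation}\label{eq:pj}
\mathbf p_j=\mathbf o+2r[j]\bigl([j]\bn_1-[j-1]\bn_0\bigr)
\end{equation}
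of norm $-1$. Suppose $x_k<1$ and $1\leq j\leq a_k-1$. Since $J_k\bn_1=\bn_1-2x_k\bn_0$,
\begin{equation}\label{eq:convex}
u_{p_j}=(1-\lambda_j)u+\lambda_jJ_ku,\qquad\lambda_j=\frac{[j-1]}{2x_k[j]} .
\end{equation}
The numbers $\lambda_j$ increase from $0$ to $1$. For a diagonal $\{o,p_j\}$ we have $\alpha\leq\lambda_j\leq1-\alpha$, where $\alpha=1/(4x_k^2)\leq1/2$.

\section{The Dirichlet domain for an admissible group}\label{sec:dirichlet}

\begin{defn}
For a vertex $v$, let $\D_v$ be the set of $z\in\hcb$ such that $f_z(v)\leq f_z(w)$ for all neighbors $w$ of $v$. For $z\in\D_v$, let $E(z,v)$ consist of $v$ and the neighbors $w$ with $f_z(w)=f_z(v)$.
\end{defn}

The main result of this section is the following.

\begin{thm}\label{thm:domain}
The map $G\to\Gamma$ is an isomorphism, $\Gamma$ is discrete, and $\D_o$ is its Dirichlet domain centered at $o$.
\end{thm}

We first study how the half-spaces of the neighbors of $o$ intersect.

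\begin{prop}\label{prop:edges}
Let $g\neq g'$ be in $G_0$ and let $z\in H(v_g)\cap H(v_{g'})$. Then $g'=gJ_k$ for some $k$ with $x_k\leq1$. If $x_k=1$, then $z=gq_k$.
\end{prop}

\begin{proof}
We may take $g=1$. By \eqref{eq:half}, $\re(z|u+g'u)\geq2$. If $g'=J_k$, the claim follows from \eqref{eq:sum}. If $g'=B^{\pm1}$, then \eqref{eq:sum} forces $t=1/4$, $z=(u+g'u)/2$ and $\re(z|u)=1$. By \eqref{eq:half}, $(z|u)$ is real, so $\kappa=0$. This contradicts $t=1/4$.
\end{proof}

For the diagonals we use coordinates centered at the midpoint of the edge $\{o,So\}$. The vector $\mathbf m=\sqrt{1-t}\,\mathbf o+\sqrt t\,\bn_1$ has norm $-1$ and is orthogonal to $\bn_1$. For each $k$ with $x_k<1$, the polar vector $\bn_0$ of $J_k$ decomposes as
\begin{equation}\label{eq:n0}
\bn_0=x_k\bn_1-x_k\sqrt t\,\mathbf m-\gamma_k\mathbf e_k,\qquad\gamma_k=\sqrt{1-(1-t)x_k^2},
\end{equation}
where $\mathbf e_k$ is a unit vector orthogonal to $\mathbf m$ and $\bn_1$. A point $z\in\hcb$ has a unique lift
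$$\mathbf z=\mathbf m+\sqrt t\,\zeta\,\bn_1+\eta_k\mathbf e_k,\qquad t|\zeta|^2+|\eta_k|^2\leq1 .$$

\begin{lem}\label{lem:sector}
Let $x_k<1$, and let $p_j\in P_k$ with $2\leq j\leq a_k-1$. Suppose that $z\in H(p_j)$, $f_z(So)\geq f_z(o)$ and $\re(z|u)\geq1$. Then $\eta_k\neq0$ and $\re\eta_k\geq\frac35|\eta_k|$.
\end{lem}

\begin{proof}
Drop the index $k$, and put
$$A=2x[j][j-1],\qquad\beta=[j]^2-[j-1]^2,\qquad b=|\beta|,\qquad\tau=3-x^{-2}\geq1 .$$
Since $\bn_j$ is a unit vector, $[j]^2+[j-1]^2=A+1$. Hence $A^2/x^2=(A+1)^2-b^2$. Also $b\leq A-1$, because $[j]\geq1$ and $[j-1]\geq1$. Therefore
$$A(\tau A-3b+1)=(A-1-b)(2A+1-b)\geq0,$$
and we obtain
\begin{equation}\label{eq:max}
\max\{b+1,\ 3b-1\}\leq\tau A .
\end{equation}

Next put $\theta=tx^2/\gamma^2$, $s=\eta/\sqrt\theta$ and $y=1-s$. Note that $t/\theta=2+t-\tau$. By \eqref{eq:pj} and \eqref{eq:n0},
$$\sqrt{1-t}\;\mathbf p_j=(1+tA)\,\mathbf m+\sqrt t\,\beta\,\bn_1+\frac{tA}{\sqrt\theta}\,\mathbf e .$$
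Up to a common factor, the products of $\mathbf z$ with $\mathbf o$, $S\mathbf o$ and $\mathbf p_j$ are thus
$$1+t\zeta,\qquad1-t\zeta,\qquad1+t(Ay-\beta\zeta).$$
By \eqref{eq:ratio}, the last two hypotheses say that $-t|\zeta|^2\leq\re\zeta\leq0$. The first says that
\begin{equation}\label{eq:inH}
2A\re y-2(\beta+1)\re\zeta+t|Ay-\beta\zeta|^2-t|\zeta|^2\leq0 .
\end{equation}
The term $-2(\beta+1)\re\zeta$ is non-negative if $\beta\geq-1$, and otherwise it is at least $-2(b-1)t|\zeta|^2$. By the Cauchy--Schwarz inequality,
$$A^2|y|^2\leq\bigl(|Ay-\beta\zeta|+b|\zeta|\bigr)^2\leq(1+b)\bigl(|Ay-\beta\zeta|^2+b|\zeta|^2\bigr).$$
As $1+b\leq A$, this gives $|Ay-\beta\zeta|^2\geq A|y|^2-b|\zeta|^2$. Substituting in \eqref{eq:inH} and using \eqref{eq:max}, we find
$$2\re y+t|y|^2\leq\tau\,t|\zeta|^2\leq\tau(1-\theta|s|^2).$$
Since $y=1-s$ and $t+\tau\theta=(2+t)\theta$, this becomes
$$2(1+t)\re s\ \geq\ \frac t\theta+(2+t)\theta|s|^2\ \geq\ 2\sqrt{t(2+t)}\;|s| .$$
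The first inequality shows that $s\neq0$. Finally, $\sqrt{t(2+t)}/(1+t)\geq3/5$ for $t\geq1/4$.
\end{proof}

\begin{prop}\label{prop:diag}
Let $\{o,p\}$ be a diagonal of a polygon $P$, and let $z\in H(p)$. Suppose that $f_z(v)\geq f_z(o)$ for both vertices $v$ next to $o$ in $P$. Then $z\notin H(p')$ for every neighbor $p'\notin P$ of $o$.
\end{prop}

\begin{proof}
Suppose that $z\in H(p')$. The two edges of $P$ at $o$ have labels in different cosets of $\langle B\rangle$. So any other label is obtained from one of them by right multiplication by an involution. After applying an element of $G_0$, we are in one of three cases.

(1). $P=P_k$ and $p'=J_lSo$, where $x_l\geq1$. By \eqref{eq:sum}, the distinct vectors $u+J_lu$ and $J_ku+J_lu$ have norm at most $2$. By \eqref{eq:convex}, $u_p+u_{p'}$ lies strictly between them. So $|u_p+u_{p'}|<2$, which contradicts \eqref{eq:half}.

(2). $P=P_k$ and $p'\in P_l$, where $l\neq k$ and $x_l<1$. If $\re(z|u)<1$, then \eqref{eq:half} and \eqref{eq:convex} give $\re(z|J_ku)>1$ and $\re(z|J_lu)\geq1$. This is impossible, since $|J_ku+J_lu|\leq2$. So $\re(z|u)\geq1$, and Lemma \ref{lem:sector} applies to both $p$ and $p'$. We have $\eta_k\mathbf e_k=\eta_l\mathbf e_l$. Writing $\langle\mathbf e_k,\mathbf e_l\rangle=e^{i\delta}$, we get
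$$\cos\delta\geq2\left(\tfrac35\right)^2-1=-\tfrac7{25}.$$
On the other hand, the unit polar vectors of $J_k$ and $J_l$ have product of modulus $1/2$. By \eqref{eq:n0} this product is $(1-t)x_kx_l+\gamma_k\gamma_le^{i\delta}$. Since $(1-t)x_k^2=(1-c_k)/2$ and $\gamma_k^2=(1+c_k)/2$, it follows that
$$\sqrt{(1-c_k^2)(1-c_l^2)}\,\cos\delta=-\tfrac12-c_kc_l .$$
Both $c_k$ and $c_l$ lie in $(2t-1,t]$, so $c_kc_l\geq-1/8$. Hence $\cos\delta\leq-3/8$, a contradiction.

(3). $\{o,p'\}$ is a diagonal of a polygon $P'$ which shares no edge at $o$ with $P$. Let $y_1,y_2$ be the vectors $gu$ of the two edges of $P$ at $o$, ordered so that $\re(z|y_1)\geq\re(z|y_2)$. Define $y_1',y_2'$ in the same way for $P'$. Let $\alpha,\alpha'\leq1/2$ be the numbers $1/(4x^2)$ of $P$ and $P'$, and put
$$y=(1-\alpha)y_1+\alpha y_2,\qquad y'=(1-\alpha')y_1'+\alpha'y_2' .$$
By \eqref{eq:half} and \eqref{eq:convex}, $\re(z|y)\geq1$ and $\re(z|y')\geq1$.

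If $y_1$ and $y_1'$ lie in the same $B$-orbit, then $\re(z|y_1+y_1')\leq2$. This forces all four numbers $\re(z|y_i)$, $\re(z|y_i')$ to equal $1$, and we may exchange $y_1'$ with $y_2'$. So we may assume that the pairs in a common $B$-orbit are $y_1,y_2'$ and $y_2,y_1'$. By \eqref{eq:gram},
$$t\re(y_1|y_2')=t\re(y_2|y_1')=-\tfrac12,\qquad t\,(y_i|y_i')\leq t,\qquad t|y|^2=t+(1-t)\alpha,$$
and likewise $t|y'|^2=t+(1-t)\alpha'$. Expanding, and using $\alpha+\alpha'\geq4\alpha\alpha'$, we get
$$t|y+y'|^2\leq4t-3t(\alpha+\alpha')+(2+4t)\alpha\alpha'\leq4t-(8t-2)\alpha\alpha'\leq4t .$$
Equality throughout would require $x^2=1/2$ for each of the four involutions that join consecutive labels in the cycle $y_1,y_2,y_2',y_1'$. Such a cycle involves all three $J_k$, because no $J_kJ_l$ has order two. We would then have $\sum x_k^2=3/2$. Therefore $|y+y'|<2$, which contradicts $\re(z|y+y')\geq2$.
\end{proof}

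The midpoint of the edge $\{o,So\}$ is $tu$. For $x_k\leq1$, let $Q_k\subset\overline\Pi_k$ be the quadrilateral with vertices $o$, $tu$, $q_k$, $tJ_ku$. It is the part of the filled polygon $P_k$ nearest to $o$.

\begin{lem}\label{lem:kite}
The segment $[o,tu]$ and the quadrilateral $Q_k$ lie in $\D_o$. On the first, $E(z,o)\subset\{o,So\}$. On the second, $E(z,o)\subset P_k$.
\end{lem}

\begin{proof}
On $[o,tu]$ we have $\re(z|gu)\leq1$ for all $g\in G_0$, strictly if $g\neq1$. We claim that the same holds on $Q_k$, strictly if $g\neq1,J_k$. It remains only to check this at $q_k$. For such $g$, the vector $gu$ is in the $B$-orbit of $u$ or of $J_ku$, say of $u$. Then $\re(q_k|u+gu)\leq2$ by \eqref{eq:sum}. Equality would give $|q_k|=1$ and $u+gu=2q_k=u+J_ku$, which is false. So $\re(q_k|gu)<1$. The lemma now follows from \eqref{eq:half} and \eqref{eq:convex}.
\end{proof}

\begin{prop}\label{prop:local}
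Let $z\in\D_v$, and suppose that $z$ is not the center of an infinite polygon containing $v$. Then $E(z,v)$ is contained in an edge or a finite polygon. Moreover, $z\in\D_w$ and $E(z,w)=E(z,v)$ for every $w\in E(z,v)$.
\end{prop}

\begin{proof}
If $E(z,v)$ contains a vertex that forms a diagonal with $v$, the first assertion follows from Proposition \ref{prop:diag}. Otherwise it follows from Proposition \ref{prop:edges}.

Let $w\in E(z,v)$ with $w\neq v$. The point $z$ is not the center of an infinite polygon containing $w$, since by Lemma \ref{lem:kite} that polygon would contain $v$. Let $w'\neq v$ be a neighbor of $w$ with $f_z(w')\leq f_z(w)$. It suffices to show that $w'$ is a neighbor of $v$. Indeed, then $f_z(w')=f_z(v)$, so $z\in\D_w$ and $E(z,w)\subset E(z,v)$. The reverse inclusion follows by symmetry.

If $\{v,w\}$ is a diagonal of $P$, then $w$ minimizes $f_z$ on $P$. Proposition \ref{prop:diag}, applied at $w$, gives $w'\in P$.

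Now let $\{v,w\}$ be an edge. If $\{w,w'\}$ is also an edge, then Proposition \ref{prop:edges} at $w$ puts $v$ and $w'$ in a common finite polygon. In particular, no vertex joined to $w$ by an edge has a smaller value of $f_z$ than $w$. So if $\{w,w'\}$ is a diagonal of $P'$, then Proposition \ref{prop:diag} applies at $w$ and gives $v\in P'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Let $\mathcal H$ be the disjoint union of the sets $\D_v\cap\hc$, with $(z,v)$ identified to $(z,w)$ for $w\in E(z,v)$. By Proposition \ref{prop:local} this is an equivalence relation. The group $G$ acts on $\mathcal H$. The space $\mathcal H$ is connected, because each $\D_v$ is star-shaped and, by Lemma \ref{lem:kite}, the two ends of an edge are identified over its midpoint.

\textbf{Local tessellation.} Fix $(z,v)$ and put $E=E(z,v)$. Any two vertices of $E$ are neighbors. All other neighbors of vertices of $E$ have a strictly larger value of $f_z$. So for $z'$ near $z$, the vertices $w\in E$ with $z'\in\D_w$ are exactly those that minimize $f_{z'}$ on $E$, and they form one class. Thus $\mathcal H\to\hc$ is a local homeomorphism. Distinct classes over a point are disjoint sets of vertices, so $\mathcal H$ is Hausdorff.

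\textbf{Completeness.} Pull the metric back to $\mathcal H$. The function $(z,v)\mapsto d(z,v)$ is $G$-invariant. It is locally a minimum of finitely many distance functions, so it is $1$-Lipschitz. Each of its sublevel sets is covered by the translates of one compact set. A Cauchy sequence stays in a sublevel set, so $\mathcal H$ is complete.

Hence $\mathcal H\to\hc$ is a covering, and therefore a homeomorphism. So over each $z\in\hc$ there is exactly one class $E(z)$. If the point $go$ is close enough to $o$, its class is both $\{o\}$ and $\{go\}$, so $g\in G_0$. This proves that $G\to\Gamma$ is injective with discrete image. A nearest orbit point $v$ to $z$ satisfies $z\in\D_v$. Thus $E(z)$ is the set of nearest orbit points, and $\D_o$ is the Dirichlet domain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schwartz}]
Here $x_1=\cos(\pi/m)$, $x_2=\cos(\pi/n)$ and $I_1I_3I_2I_3=SJ_3$. If $SJ_3$ is not elliptic, then $x_3\geq1$. So $\Gamma$ is admissible, $G$ is the abstract triangle group, and Theorem \ref{thm:domain} applies. Conversely, $SJ_3$ has infinite order in the abstract group, since it is loxodromic when $x_3=x_1+x_2$. So it cannot be elliptic in a discrete and faithful representation.
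\end{proof}

The tessellation extends to $\Omega$. Let $z\in\D_v\cap\partial\hc$ be as in Proposition \ref{prop:local}. The local tessellation argument covers a neighborhood of $z$ by the $\D_w$ with $w\in E(z,v)$. This neighborhood contains finitely many orbit points, so $z\in\Omega$. Conversely, if $z\in\Omega$, then $f_z$ tends to infinity on $\Gamma o$ and attains its minimum. Hence
\begin{equation}\label{eq:omega}
\hc\cup\Omega=\bigcup_v\bigl(\D_v\setminus\{\text{centers of infinite polygons containing }v\}\bigr).
\end{equation}
Each $\D_v$ is the closure of $\D_v\cap\hc$. So the class $E(z)$ is well defined on all of $\hc\cup\Omega$, and $E(z')\subset E(z)$ for $z'$ near $z$.

\section{The 3-manifold at infinity of an admissible group}\label{sec:manifold}

We prove Theorem \ref{thm:main} in the following form.

\begin{thm}\label{thm:filling}
The group $\Gamma^+$ acts freely on $\Omega$. The quotient is obtained from $N$ by filling the $k$-th cusp with slope $a_k-2$ if $x_k<1$, leaving it unfilled if $x_k=1$, and filling it with slope $-2$ if $x_k>1$.
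\end{thm}

\subsection{A spine}
For a cell $\sigma$, let $\bar\sigma$ be its convex hull in $\hc$. By Lemma \ref{lem:kite}, $E(z)\subset\sigma$ for all $z\in\bar\sigma$.

\begin{lem}\label{lem:embedded}
The sets $\bar\sigma$ form a locally finite embedded $2$-complex in $\hc$.
\end{lem}

\begin{proof}
Only the cells containing $o$ meet $\D_o$. They meet it in the half-edges at $o$ and the quadrilaterals $gQ_k$. Now $gQ_k$ lies in the sector spanned by $gu$ and $gJ_ku$. So it is enough to see that these sectors meet only along common boundary rays.

In the eigenbasis of $B$, the two $B$-orbits in $G_0u$ span the real planes $\{(\lambda u_1,\bar\lambda u_2)\}$ and $\{(\lambda u_2,\bar\lambda u_1)\}$, $\lambda\in\mathbb C$. If $\kappa\neq0$, these planes are complementary in $\mathbb C^2$. Each sector is spanned by one vector from each orbit, and the claim follows.

If $\kappa=0$, we may suppose that $x_3=x_1+x_2>1$ and that $u$ is real. Then $u$ lies in a chamber of $G_0$ bounded by the mirrors of $J_1$ and $J_2$. The sectors of types $1$ and $2$ are the six sectors between consecutive vectors $gu$.
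\end{proof}

Suppose $x_k=1$, and let $h\subset\Pi_k$ be a closed horodisk centered at $q_k$. We call $C=\pi^{-1}(h)$ and its translates \emph{cusp regions}.

\begin{lem}\label{lem:cusp}
If the horodisks are small enough, then $C\subset\hc\cup\Omega$ and $E(z)\subset P_k$ on $C$. Distinct cusp regions are disjoint. The complement of their interiors in $\hc\cup\Omega$ is compact modulo $\Gamma$.
\end{lem}

\begin{proof}
Let $R=\{z\neq q_k: f_z(o)\leq f_z(p_{\pm1})\}$. The vector $\bn_1-\bn_0$ is a lift of $q_k$. So by \eqref{eq:pj}, $\langle\mathbf z,\mathbf p_j\rangle$ is a polynomial of degree exactly two in $j$ for every $z\neq q_k$. Hence the translates of $R$ by $\langle SJ_k\rangle$ form a locally finite cover of $\hcb\setminus\{q_k\}$.

By Lemma \ref{lem:kite}, $q_k$ has an open neighborhood $O$ on which $f_z(p)>f_z(o)$ for all neighbors $p\neq p_{\pm1}$ of $o$. We choose these neighborhoods disjoint for the different infinite polygons at $o$. By \eqref{eq:omega}, $O\cap R\subset\hc\cup\Omega$, and $E(z)\subset P_k$ there. The set $\pi(R\setminus O)$ is compact in $\overline\Pi_k\setminus\{q_k\}$. So $C\cap R\subset O$ when $h$ is small. As $C$ is invariant under $SJ_k$, the first two sentences of the lemma follow.

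Finally, $\overline\Pi_k\setminus(\{q_k\}\cup\operatorname{int}h)$ is compact modulo $SJ_k$, and so is its preimage under $\pi$. By local finiteness, $\D_o\setminus\operatorname{int}C$ does not accumulate at $q_k$. Now use \eqref{eq:omega}.
\end{proof}

Choose $\varepsilon_0\gg\varepsilon_1\gg\varepsilon_2>0$. Let $U_\sigma$ be the closed $\varepsilon_{\dim\sigma}$-neighborhood of $\bar\sigma$, and put $U=\bigcup_\sigma U_\sigma$. By the last two lemmas and compactness, the constants and the horodisks can be chosen so that:
\begin{itemize}
\item $E(z)\subset\sigma$ for all $z\in U_\sigma$;
\item if $z\in\partial U$ lies in $U_\sigma$ and in $U_{\sigma'}$, then one of $\sigma,\sigma'$ is a face of the other;
\item $U$ meets each cusp region in the normal $\varepsilon_2$-disk bundle over its horodisk.
\end{itemize}

\begin{prop}\label{prop:flow}
There is a $\Gamma$-equivariant homeomorphism $\partial U\to\Omega$.
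\end{prop}

\begin{proof}
Let $Z=(\hc\cup\Omega)\setminus\operatorname{int}U$. A tangent vector at $z\in Z\cap\hc$ is \emph{ascending} if it gives a positive derivative to $d(\cdot,v)$ for all $v\in E(z)$, and to $d(\cdot,\bar\sigma)$ for all $\sigma$ with $z\in U_\sigma$. A vector at $z\in\Omega$ is ascending if it points transversely out of the ball.

Ascending vectors exist at every $z\in Z\cap\hc$. Indeed, some cell $\sigma_0$ contains $E(z)$ and all the cells $\sigma$ just mentioned. We have $z\notin\bar\sigma_0$. In non-positive curvature, the direction pointing away from the convex set $\bar\sigma_0$ strictly increases the distance to each of its points.

The ascending vectors at a point form a convex cone. A smooth field that is ascending at $z$ is ascending near $z$, because $E(z')\subset E(z)$ for nearby $z'$. For $z\in\Omega$ this also uses $\cosh^2(d(z',v)/2)=f_{z'}(v)^2/(1-|z'|^2)$. A partition of unity therefore gives a smooth $\Gamma$-invariant ascending field on $Z$. On the cusp regions, shrunk slightly, we take it to be the radial field in the fibers of $\pi$, which is ascending there.

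In a cusp region every orbit runs from $\partial U$ to $\Omega$. The rest of $Z$ is a union of orbits, and its closure is compact modulo $\Gamma$. There $d(\cdot,\Gamma o)$ increases at a rate bounded below by a positive constant, and the field is transverse to $\Omega$. So every orbit reaches $\Omega$ in finite forward time and $\partial U$ in finite backward time. It meets each of them once, and the hitting times are continuous. Following the orbits gives the homeomorphism.
\end{proof}

\subsection{A surgery description}
The group $\Gamma^+$ is transitive on vertices, on edges, and on the polygons of each type. The stabilizers of $o$, $\{o,So\}$ and $P_k$ in $\Gamma^+$ are $\langle B\rangle$, the trivial group and $\langle SJ_k\rangle$. Their non-trivial elements fix no point of $\hc$ other than $o$ or $q_k$. So $\Gamma^+$ acts freely on $\partial U$, and hence on $\Omega$.

Let $U^1$ be the union of the $U_\sigma$ over vertices and edges, and put $Y=\partial U^1/\Gamma^+$. Thus $Y$ is the sphere $\partial U_o$ modulo $B$, with two balls removed and a tube $S^2\times[0,1]$ attached. The tube surrounds the edge $\{o,So\}$, and its far end is brought back to $o$ by $J_1S$.

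The curve $\bar P_k\cap\partial U^1$ projects to a knot $L_k\subset Y$. It consists of an arc of the sphere, in the sector spanned by $u$ and $J_ku$, and an arc of the tube lying in $\Pi_k$. We round the corners. The normal bundle of $L_k$ in $Y$ comes from $i\,T\Pi_k$. Orient $\Pi_k$, and orient the curve as the boundary of the part of $\bar P_k$ outside $U^1$. Let $\mu_k$ be the normal circle, oriented by $\Pi_k$. Let $\ell_k$ be the push-off of $L_k$ in the direction $i\mathbf t$, where $\mathbf t$ is the tangent vector. The pair $(\ell_k,\mu_k)$ is defined up to a common sign.

\begin{prop}\label{prop:surgery}
The manifold $\Omega/\Gamma^+$ is obtained from $Y$ by removing $L_k$ for each $k$ with $x_k=1$, and by surgery on $L_k$ with slope $a_k\ell_k-\mu_k$ for each $k$ with $x_k<1$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:flow} we may work with $\partial U$. It arises from $\partial U^1$ as follows. For each polygon $P$, remove a tubular neighborhood of $\bar P\cap\partial U^1$, and insert the normal circle bundle over $F=\bar P\setminus\operatorname{int}U^1$.

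If $P$ is infinite, this bundle modulo the stabilizer of $P$ is $T^2\times[0,\infty)$. If $P=P_k$ is finite, the bundle is $F\times S^1$ with $F$ a disk, and $SJ_k$ rotates both factors through $2\pi/a_k$. The quotient is a solid torus whose meridian is the image of $\partial F\times\{\mathrm{pt}\}$. The vector $\mathbf t$ turns once along $\partial F$. So the preimage of $\ell_k$ is homologous to $\partial F+\mu_k$ in $\partial F\times S^1$. This preimage covers $\ell_k$ with degree $a_k$, while $\mu_k$ maps homeomorphically. The meridian is therefore $a_k\ell_k-\mu_k$.
\end{proof}

The manifold $Y$, the knots $L_k$ and the classes $\ell_k,\mu_k$ are built from $u$ alone. They make sense for every $u$ with $|u|>1$ and $\kappa>0$, whether or not the group is discrete. They vary continuously with $u$, and the three knots stay disjoint by the sector argument in Lemma \ref{lem:embedded}. The set of such $u$ is connected. By isotopy extension, the topological type of $(Y,L_k,\ell_k,\mu_k)$ does not depend on $u$.

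If $\kappa=0$, Proposition \ref{prop:surgery} uses only two of the knots. They are disjoint, so a small perturbation of $u$ reduces this case to $\kappa>0$.

\subsection{Identification of the link exterior}

\begin{prop}\label{prop:magic}
There is a homeomorphism $Y\setminus(L_1\cup L_2\cup L_3)\cong N$ under which
$$\ell_k=\mathfrak m_k+n\,\mathfrak d_k,\qquad\mu_k=-\varepsilon\,\mathfrak d_k,\qquad\text{where }\ \mathfrak d_k=\mathfrak l_k-2\mathfrak m_k .$$
Here $n\in\mathbb Z$ and $\varepsilon=\pm1$ do not depend on $k$.
\end{prop}

\begin{proof}
We may take $u=(\sqrt2,0)$ in the eigenbasis of $B$. The map $T=\operatorname{diag}(1,\omega)$ commutes with $S$ and $B$, and permutes the $J_k$ cyclically. So it acts on $Y$, and permutes the knots $L_k$ cyclically together with the pairs $\pm(\ell_k,\mu_k)$. We describe $Y/T$.

The quotient of the sphere by $\langle B,T\rangle$ is again a $3$-sphere, with coordinates $z_1^3,z_2^3$. The branch locus is the Hopf link $z_1z_2=0$. The nine arcs on the sphere all project to the arc where both coordinates are non-negative. This arc is a cocore of a Hopf band bounded by the Hopf link. So the complement of a neighborhood of the arc is a ball $D^2\times[0,1]$, in which the branch locus is a clasp: two arcs hooked once, one based on each end disk.

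On the tube, $T$ is a rotation of the factor $S^2$. In its quotient, the branch locus and the image of the $L_k$ are three parallel arcs. Removing a neighborhood of the last one leaves $D^2\times[0,1]$ with two vertical branch arcs.

Hence the exterior of the image of the $L_k$ in $Y/T$ is a solid torus $V$, and the $\mu_k$ project to its meridian. The branch locus $K\subset V$ is a clasp closed up with some number of half twists. A full twist is undone by a homeomorphism of $V$, and a half twist exchanges the clasp with its mirror image. So $V$ embeds in $S^3$ in such a way that $K$ and the core $K'$ of the complementary solid torus form a Whitehead link.

The exterior of $L_1\cup L_2\cup L_3$ is a $3$-fold cyclic cover of $V$ branched over $K$. It has three boundary tori, so the monodromy is trivial on the meridian of $K'$. It is therefore the exterior of the preimage of $K'$ in the $3$-fold cyclic cover of $S^3$ branched over the unknot $K$. The two components of the Whitehead link are interchangeable, so $K'$ is a single clasp closed up around the axis $K$. Its preimage is the chain of three equal clasps, namely $6^3_1$, and $T$ is its rotation of order three. We orient $S^3$ as in Subsection \ref{sub:magic}.

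The meridian of $V$ is a longitude of $K'$. So its lifts are $\mathfrak l_k+e\,\mathfrak m_k$ for one integer $e$. These three curves bound the preimage of a meridian disk of $V$. Their sum in $H_1(N)$ is $(2+e)\sum\mathfrak m_k$, so $e=-2$ and $\mu_k=\pm\mathfrak d_k$. Finally, $\ell_k$ meets $\mu_k$ once. So it has the stated form after a choice of the common sign, and $T$ shows that $n$ and $\varepsilon$ are independent of $k$.
\end{proof}

\subsection{The filling slopes}

\begin{proof}[Proof of Theorem \ref{thm:filling}]
By Proposition \ref{prop:magic},
$$a\ell_k-\mu_k=a\,\mathfrak m_k+(an+\varepsilon)\,\mathfrak d_k .$$
The integers $n$ and $\varepsilon$ are the same for all admissible groups. We compute them from the $\mathbb R$-Fuchsian $(3,a,a)$ triangle groups, $a\geq4$. These are admissible, with $x_1=x_2=\cos(\pi/a)$ and $x_3=2\cos(\pi/a)>1$.

For such a group, $\Omega$ is the unit normal bundle of the invariant Lagrangian plane. Multiplication by $i$ identifies it with the unit tangent bundle. So $\Omega/\Gamma^+$ is the unit tangent bundle of the orbifold $S^2(3,a,a)$. Its first homology has order
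$$3a^2\Bigl(1-\frac13-\frac2a\Bigr)=2a(a-3).$$
By Proposition \ref{prop:surgery}, the same manifold is the filling of $N$ along $a\ell_1-\mu_1$, $a\ell_2-\mu_2$ and $\mu_3$. With $q=an+\varepsilon$, the order is therefore the absolute value of
$$\det\begin{pmatrix}a-2q&q&q\\ q&a-2q&q\\ 1&1&-2\end{pmatrix}=2a(3q-a).$$
Thus $|(3n-1)a+3\varepsilon|=a-3$ for all $a\geq4$. This forces $n=0$ and $\varepsilon=1$.

We conclude that $a_k\ell_k-\mu_k=(a_k-2)\mathfrak m_k+\mathfrak l_k$, and that $\mu_k$ has slope $-2$. The theorem now follows from Proposition \ref{prop:surgery}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:hyp}, the group $\Delta_{3,a_1,a_2;a_3}$ is admissible. Theorem \ref{thm:domain} gives discreteness and the presentation. Theorem \ref{thm:filling} identifies the manifold at infinity with $N[a_1,a_2,a_3]$. All the slopes are at least $2$, and \eqref{eq:hyp} excludes the triple $(4,4,4)$. So this manifold is hyperbolic by the result of \cite{MP} recalled in Subsection \ref{sub:magic}.
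\end{proof}

\end{document}
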